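\documentclass[11pt]{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\z}{\mathfrak{z}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\varepsilon}

\begin{document}

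\title[Hyperbolicity and the Lichnerowicz conjecture]{Hyperbolic dynamics and the Lorentzian Lichnerowicz conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Lorentzian Lichnerowicz conjecture predicts that a closed Lorentz manifold is conformally flat unless its conformal group preserves a metric in the conformal class. We prove it for $C^\infty$ metrics, in every dimension $n\geq 4$, in two situations: when the conformal group has exponential growth, and when a single conformal transformation has a nonzero Lyapunov exponent on a set of positive volume where the Weyl tensor is nonzero. The group may be discrete, and the metric need not be analytic. The case of zero exponents remains open.
\end{abstract}

\maketitle

\section{Introduction}

Kowalsky \cite{Kow} showed that a simple Lie group with finite center acting nonproperly and isometrically on a Lorentz manifold is locally isomorphic to $O(1,m)$ or $O(2,m)$. Deffaf, Melnick and Zeghib \cite{DMZ} determined the geometry of such actions. Their work belongs to the program of D'Ambra and Gromov \cite{DG}, according to which a rigid geometric structure with strong enough dynamics should be classifiable. The central open problem of this program in Lorentz signature concerns conformal transformations, and it assumes nothing about the acting group.

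\subsection{Framework}
A closed pseudo-Riemannian manifold $(M,g)$ is \emph{essential} if $\Conf(M)$ preserves no smooth metric conformal to $g$. By Ferrand \cite{Fe} and Obata \cite{Ob}, the round sphere is the only Riemannian example. Lorentz examples are abundant \cite{Fr1}, but all the known ones have the same local geometry.

\begin{conjecture}[see \cite{DG}]\label{llc}
An essential closed Lorentz manifold of dimension at least $3$ is conformally flat.
\end{conjecture}

The analogous statement is false in higher signature \cite{Fr3}.

\subsection{Other works}
For real-analytic metrics, Conjecture \ref{llc} was proved by Melnick and Pecastaing \cite{MP} when $\pi_1(M)$ is finite, and by Frances and Melnick \cite{FM2} for conformal flows in dimension $3$. A local analytic version appears in \cite{DFMPZ}, and locally homogeneous manifolds are studied in \cite{Me} and \cite{LMZ}.

For smooth metrics, the closest results are Pecastaing's. He proved the conjecture for essential actions of connected semisimple groups \cite{Pe1}, and found conformally flat open subsets for certain essential actions of connected solvable groups \cite{Pe2}. \emph{Isometry} groups of exponential growth were studied by Frances \cite{Fr4}.

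\subsection{Results}
Throughout, $(M,g)$ is a closed, connected, $C^\infty$ Lorentz manifold of dimension $n\geq4$. We write $W$ for its Weyl tensor and $\Omega$ for the open set where $W\neq0$. The \emph{exponents of $f$ vanish at $x$} if $\frac1k\log\|(D_xf^k)^{\pm1}\|\to0$ as $k\to+\infty$. A locally compact group has \emph{subexponential growth} if, for every compact subset $S$, the Haar measure of $S^k$ is at most $e^{o(k)}$. Otherwise it has \emph{exponential growth}.

\begin{theorem}\label{main}
Suppose that $M$ is essential.
\begin{enumerate}
\item For every $f\in\Conf(M)$, the exponents of $f$ vanish almost everywhere on $\Omega$.
\item If $\Conf(M)$ has exponential growth, then $M$ is conformally flat.
\end{enumerate}
\end{theorem}

Thus Conjecture \ref{llc} holds as soon as one conformal transformation has a nonzero exponent on a subset of $\Omega$ of positive volume. It also holds if $\Conf(M)$ is nonamenable, or has a discrete, finitely generated subgroup which is solvable but not virtually nilpotent.

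The proof divides according to whether a finite volume is preserved. When none is, we show that hyperbolicity is incompatible with curvature.

\begin{theorem}\label{nomeasure}
Let $\Gamma\subset\Conf(M)$ be a subgroup, and $E\subset\Omega$ a measurable $\Gamma$-invariant set carrying no nonzero, finite, absolutely continuous $\Gamma$-invariant measure. Then, for each $f\in\Gamma$, the exponents of $f$ vanish almost everywhere on $E$.
\end{theorem}

In the other case we prove a local-to-global theorem, which we state for random products. A \emph{stationary sequence} in a group $G\subset\Conf(M)$ is a shift-invariant probability measure ${\bf P}$ on $S^{\Z}$, where $S\subset G$ is compact. For $a\in S^{\Z}$, put $f^a_k=a_{k-1}\cdots a_0$.

\begin{theorem}\label{localglobal}
Let $G\subset\Conf(M)$ preserve an open set $V$ and a metric $\hat g=\phi g$ on $V$, where $\phi$ is smooth, positive and bounded. Suppose that, for some stationary sequence in $G$,
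$$\lim_{k\to\infty}\tfrac1k\log\|D_xf^a_k\|>0$$
on a subset of $S^{\Z}\times V$ of positive measure. Then $G$ preserves a smooth metric conformal to $g$ on all of $M$.
\end{theorem}

\begin{example}
On the Hopf manifold $(\R^{1,n-1}\setminus\{0\})/\langle2\,\mathrm{Id}\rangle$, the map $(u,y,v)\mapsto(u,e^{-1}y,e^{-2}v)$, written in lightlike coordinates, preserves no metric. Its exponents are $0,-1,-2$ almost everywhere. Here $\Omega$ is empty.
\end{example}

\begin{example}
Let $M={\bf T}^2\times N$, where ${\bf T}^2$ is a flat Lorentz torus with an Anosov isometry and $N$ is a closed, nonflat Riemannian manifold. Then $\Omega\neq\emptyset$ and there are nonzero exponents everywhere. So essentiality is needed in Theorem \ref{main} (1).
\end{example}

\subsection{On the present contribution}\

$\bullet$ {\it What is not proved:} We do not obtain the whole of Conjecture \ref{llc}. Theorem \ref{main} leaves open the case of a group of subexponential growth whose elements have zero exponents almost everywhere on $\Omega$, as unipotent flows do.

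$\bullet$ {\it Borrowed techniques:} Lightlike hypersurfaces attached to a divergent sequence, and the fact that they cannot cross, come from Zeghib \cite{Ze}; they are also the main tool of \cite{DMZ}, \S5. Following the holonomy of a conformal map along a path, and using it to constrain $W$, is the method of \cite{Fr2} and \cite{FM1}. Lyapunov exponents were applied to conformal actions in \cite{Pe1} and \cite{Pe3}. We also use Hopf's classical argument for ergodicity.

$\bullet$ {\it New arguments:} Theorem \ref{nomeasure} rests on a length estimate for a foliation of a timelike strip (Proposition \ref{notube}). For Theorem \ref{localglobal} we spread one Lorentz orbit over the whole manifold, as \cite{DMZ}, \S7 does for $O(2,m)$. Here no Lie group is given, and the orbit is an ergodic component. Its finite volume is what prevents degeneration (Lemma \ref{volume}).

\medskip
\emph{Notation and Terminology}: Norms on $M$ refer to the Riemannian metric obtained by reversing the sign of $g$ on a timelike line field. For $f\in\Conf(M)$, write $f^*g=e^{2\sigma(f,\cdot)}g$. Since $\int e^{n\sigma}=\vol(M)$,
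\begin{equation}\label{cheb}
\vol\{x:\sigma(f,x)>s\}\leq e^{-ns}\vol(M).
\end{equation}
Points of $\R^{1,n-1}$ are written $w=(u,y,v)$, with $y\in\R^{n-2}$ and $\ip ww=2uv+|y|^2$. The first and last basis vectors are $e_u$ and $e_v$. For sequences, $\lesssim$ and $\asymp$ denote comparison up to constants independent of the index.

\section{Background: holonomy of a conformal map}\label{background}

\subsection{The Cartan bundle}
Let $P$ be the group of M\"obius transformations of $\R^{1,n-1}$ fixing $0$. Its elements are the maps
\begin{equation}\label{mobius}
h(w)=\frac{L\left(w+\frac12\ip ww\alpha\right)}{\rho(w)},\qquad
\rho(w)=1+\ip\alpha w+\tfrac14\ip\alpha\alpha\ip ww ,
\end{equation}
with $L\in CO(1,n-1)$ and $\alpha\in\R^{1,n-1}$. If $L$ has conformal factor $e^\sigma$, then $D_wh$ has conformal factor $e^\sigma/|\rho(w)|$, and
\begin{equation}\label{derivative}
\rho\,D_wh=L\big(dw+\ip w{dw}\alpha\big)-h(w)\,d\rho .
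\end{equation}
We also view $P$ as the stabilizer in $O(2,n)$ of the ray through an isotropic vector $o$. Then $\g=\mathfrak o(2,n)=\R^{1,n-1}\oplus\p$.

Let $\pi:B\to M$ be the normal Cartan bundle, with group $P$ and Cartan connection $\omega$ (see \cite{CS}, \cite{Ko}). We call its points \emph{frames}; a frame over $x$ identifies $T_xM$ conformally with $\R^{1,n-1}$. Each $\xi\in\g$ gives a \emph{constant field} $\omega^{-1}(\xi)$, whose time-one map is $b\mapsto\exp(b,\xi)$. The bracket of two constant fields at $b$ is $[\xi,\eta]-\kappa_b(\xi,\eta)$, where the curvature $\kappa$ vanishes if $\xi$ or $\eta$ lies in $\p$. The group $\Conf(M)$ acts freely and properly on $B$, preserving $\omega$. Conformal vector fields lift to $B$. Through $\omega$, they become the parallel sections of a linear connection on $\mathcal A=B\times_P\g$.

The \emph{lift from $b$} of a path $w(s)$ starting at $0\in\R^{1,n-1}$ is the path $b(s)$ with $b(0)=b$ and $\omega(\dot b)=\dot w$.

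\begin{lemma}\label{follow}
Let $f(b)=b'h$ with $h\in P$, and let $\rho>0$ along $w(s)$. Let $b(s)$ be the lift of $w$ from $b$, and $b'(s)$ the lift of $h(w)$ from $b'$. In the frames $b(s)$ and $b'(s)$, the derivative of $f$ is $D_{w(s)}h$.
\end{lemma}

\begin{proof}
Let $T_w$ be translation by $w$, and $h_s=T_{h(w(s))}^{-1}hT_{w(s)}\in P$. The path $b'(s)h_s$ has the same $\omega$-velocity as $hT_{w(s)}$ has in the model, namely $\dot w$. It therefore equals $f(b(s))$.
\end{proof}

Let $B_0\subset B$ be the compact set of frames given by the Levi-Civita connection of $g$ which are isometric for both $g$ and the Riemannian metric. There is $\eps_0>0$ such that paths of length at most $\eps_0$ lift from $B_0$ into a fixed compact set. Conversely, every short curve in $M$ is the projection of such a lift, of comparable length. The same holds for any compact set of frames. So when $w$ and $h(w)$ are both short, Lemma \ref{follow} computes $Df$ up to bounded factors.

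Given $f$ and $x$, we can choose $b,b'\in B_0$ over $x$ and $fx$ so that $f(b)=b'h$ with
\begin{equation}\label{normal}
L=\diag(e^{\sigma+t},e^\sigma,\dots,e^\sigma,e^{\sigma-t}),\quad t\geq0,\qquad\alpha=(\theta,\beta,\gamma).
\end{equation}
Here $\sigma=\sigma(f,x)$, and we put $A=e^{\sigma+t}=\|D_xf\|$. The norm $N(f,x)=\|\Ad h\|\geq1$ of $f$ on $\mathcal A_x$ is submultiplicative. It is bounded by a polynomial in $\|(D_xf)^{\pm1}\|$ and $|d_x\sigma(f,\cdot)|$.

\begin{lemma}\label{packing}
There is $C$ such that, for all $x\in M$ and $R\geq2$, the set $F=\{f:N(f,x)\leq R\}$ has left Haar measure at most $R^C$.
\end{lemma}

\begin{proof}
Give $B$ the invariant volume defined by $\omega$. Take $b\in B_0$ over $x$, and a slice $D$ at $b$ for the free and proper action, of radius $c/R$ with $c$ small. The volume of $F\cdot D$ is at least $c'R^{-\dim B}$ times the measure of $F$. Since $\exp(b'h,\xi)=\exp(b',\Ad(h)\xi)h$, the set $F\cdot D$ lies in $B_1\cdot\{h:\|\Ad h\|\leq R\}$ for a fixed compact $B_1$. This set has volume polynomially bounded in $R$.
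\end{proof}

\subsection{The Weyl tensor}
We regard $W$ as a $(1,3)$-tensor, so that it is conformally invariant. In a frame, write $W=\sum_{j=-2}^2W_j$, where pulling back by $\diag(e^t,1,\dots,1,e^{-t})$ multiplies $W_j$ by $e^{jt}$. In the frames \eqref{normal},
\begin{equation}\label{weights}
W_j(x)=e^{2\sigma+jt}\,W_j(fx).
\end{equation}
Say that $W_x$ is \emph{radiative along} the lightlike line $\ell=\R e_v$ if $W_j=0$ for all $j\leq0$. This depends only on $\ell$; these are the types III, N and O. A tensor which is radiative along two distinct lines is zero, as one sees by putting $e_u$ and $e_v$ on them.

\begin{lemma}\label{weyl}
We have $|W_x|\leq C\|D_xf\|^2$. Suppose that $x_k\to x$ and $\sigma(f_k,x_k)\to-\infty$. Then $W_x$ is radiative along any limit of the lines $\R e_v$ of \eqref{normal}, and along any limit of unit lightlike vectors $\xi_k$ with $|Df_k\xi_k|=o(\|D_{x_k}f_k\|)$.
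\end{lemma}

\begin{proof}
Use \eqref{weights}. The $u$-coordinate of $\xi_k$ tends to $0$, so $\R\xi_k$ is asymptotic to $\R e_v$.
\end{proof}

\section{Properties of collapsing sequences}\label{collapse}

A sequence $f_k$ \emph{collapses at $x_k$} if $\sigma(f_k,x_k)\to-\infty$. Let $Z$ be the set of limits of such points $x_k$, over all sequences in a given subgroup of $\Conf(M)$. It is closed and invariant under that subgroup.

In this section $f_k$ collapses at $x_k\to x$. We use the notation \eqref{normal}, omit the index $k$, and pass freely to subsequences. The paths below consist of at most two rational arcs of bounded degree. So if $h(w)\to0$ uniformly along one of them, then the length of its image tends to $0$.

\subsection{A contracted hypersurface}
Let $p_\theta\in P$ be given by $L=\mathrm{Id}$ and $\alpha=\theta e_u$. Then $h=h^0p_\theta$, where $h^0$ has the same $L$ and $\alpha=(0,\beta,\gamma)$. Its denominator is
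$$\rho^0=1+\beta\cdot y+\gamma u+\tfrac14|\beta|^2(2uv+|y|^2).$$
Say that $y$ \emph{avoids $-\beta$} if the angle between them is bounded below whenever both are nonzero.

\begin{fact}\label{plane}
Suppose $|\gamma|\lesssim1+A+|\beta|^2$. If $w=(0,y,v)$ is bounded and $y$ avoids $-\beta$, then $\rho^0(w)\gtrsim1+|\beta|^2|y|^2$ and $h^0(w)\to0$.
\end{fact}

\begin{proof}
The first claim is elementary. We have
$$\rho^0h^0(w)=\big(0,\ e^\sigma(y+\tfrac12|y|^2\beta),\ e^{\sigma-t}(v+\tfrac12|y|^2\gamma)\big)$$
and $e^{\sigma-t}A=e^{2\sigma}$. Hence $|h^0(w)|\lesssim e^\sigma$.
\end{proof}

If $\theta$ is bounded, we may replace $b$ by the bounded frame $b^0=bp_\theta^{-1}$, which replaces $h$ by $h^0$. We then define
$$\Sigma_k=\pi\exp\big(b^0,\{u=0,\ |w|<\eps_1\}\big),$$
where $\eps_1$ depends only on the bound for $\theta$. These hypersurfaces converge smoothly to a hypersurface $\Sigma$, tangent at $x$ to the limit of $e_v^\perp$. The \emph{shadow} of $\Sigma$ is the $2$-dimensional part where $y$ is a nonnegative multiple of the limit direction of $-\beta$. Fact \ref{plane} applies along the ray to any point outside the shadow.

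When $\theta$ is large we use a cone instead. Replacing both frames by their negatives, assume $\theta>0$, and put
$$w(r,\eta)=(0,0,-1/\theta)+r\,(-\tfrac12|\eta|^2,\eta,1),\qquad r>0 .$$
Then $w(1/\theta,0)=0$, and $p_\theta(w(r,\eta))=(0,\ \eta/\theta,\ 1/\theta-1/(\theta^2r))$. At this point $p_\theta$ has conformal factor $1/(\theta r)$, and it maps $\partial_rw$ to $e_v/(\theta r)^2$. Fact \ref{plane} therefore gives:

\begin{fact}\label{cone}
Suppose $|\gamma|\lesssim1+A+|\beta|^2$, $\theta\gtrsim1$ and $\theta r\gtrsim1$. Let $\eta$ be bounded and avoid $-\beta$. Then at $w(r,\eta)$ we have $\rho\gtrsim1$, $h\to0$, and $|Dh(\partial_rw)|\lesssim e^{-t}\|Dh\|$.
\end{fact}

\begin{lemma}\label{Zbig}
If $x\in Z$, then $Z$ contains either the germ of one half of the light cone of $x$, or a germ of hypersurface through $x$ with lightlike tangent space at $x$.
\end{lemma}

\begin{proof}
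A short path along which $\rho\gtrsim1$ and $h\to0$ ends at collapsing points.

Suppose $|\alpha|\lesssim1+A$. If $\theta$ is bounded, then $\Sigma\subset Z$ by Fact \ref{plane}, as $Z$ is closed. If $\theta\to\infty$, move $\eta$ radially at $r=1/\theta$, and then increase $r$. These paths converge to lightlike geodesics from $x$. By Fact \ref{cone}, a dense set of generators of a half-cone lies in $Z$.

Suppose now that $|\alpha|/(1+A)\to\infty$, and let $\alpha/|\alpha|\to\alpha_\infty$. If $\alpha_\infty$ is causal, the lightlike $w$ with $\ip{\alpha_\infty}w>0$ are dense in a half-cone, and they satisfy $\rho(sw)\gtrsim1+s|\alpha|$ for $s\geq0$. If $\alpha_\infty$ is spacelike, choose a lightlike hyperplane containing it. As $n\geq4$, a dense set of its vectors $w$ span a spacelike plane with $\alpha_\infty$, and these satisfy $\rho(sw)\gtrsim1+s^2|\alpha|^2$. In both cases $|h(sw)|\lesssim A/|\alpha|\to0$.
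\end{proof}

\subsection{Collapse at a nonflat point}

\begin{lemma}\label{bounds}
If $x\in\Omega$, then $1+|\beta|^2+|\gamma|\lesssim A$, and $|\theta|\leq2/\eps_0$ for large $k$.
\end{lemma}

\begin{proof}
By Lemma \ref{weyl}, $A\gtrsim1$, so $t\to\infty$. By \eqref{derivative}, $D_wh^0\to0$ at bounded points $w$ where
\begin{equation}\label{kill}
h^0(w)\to0,\qquad A=o(\rho^0),\qquad|\beta|^2+|\gamma|\lesssim\rho^0 .
\end{equation}
Since $W\neq0$ near $x$, the derivative $Df_k$ cannot tend to $0$ at points close to $x$.

\emph{Step 1: $|\gamma|\lesssim A+|\beta|^2$.} Otherwise, follow the $u$-axis for a small fixed distance in the direction $\gamma u>0$. Along this axis $p_\theta$ is the identity to first order, and $|h|\leq A/|\gamma|\to0$. At the endpoint \eqref{kill} holds, a contradiction.

\emph{Step 2: if $\theta>2/\eps_0$, then $W$ vanishes at the vertex.} By the vertex we mean the limit $z$ of the endpoints of the lifted segments from $0$ to $(0,0,-1/\theta)$. Fix a small $r_0>0$, and a unit vector $\eta_1$ with $\beta\cdot\eta_1\geq0$. Go from $0$ to $w(r_0,0)$, and then to $w(r_0,\eta_1)$ at constant $r$. By Fact \ref{cone} and Lemma \ref{weyl}, $W$ is radiative along $e_v$ at the limit of the first point, and along $(-\frac12,\eta_1,1)$ at the limit of the second. As $r_0\to0$, the two limit frames converge to one frame over $z$. Hence $W_z=0$.

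If $\theta\to\infty$, then $z=x$, which is excluded. So $\theta$ is bounded, and we may use the frames $b^0$.

\emph{Step 3: $|\beta|^2\lesssim A$.} Otherwise, move a small fixed distance in the direction $(0,\beta,0)$. By Fact \ref{plane} and Step 1, \eqref{kill} holds at the endpoint.

\emph{Step 4: $\theta>2/\eps_0$ is impossible.} Let $b^0(v)$, $v\leq0$, be the lift of the $v$-axis from $b^0$. As $v\to-\infty$ it runs over the segment of Step 2. It differs from the bounded frames along that segment by $Dp_\theta^{-1}=\diag(1,\delta,\dots,\delta,\delta^2)$, where $\delta=1/(1-\theta v)\leq1$. Let $W(v)$ be the limit, as $k\to\infty$, of the components of $W$ in $b^0(v)$. Pulling back Weyl tensors by a conformal linear map $C$ has norm $O(\|C\|^2)$. So Step 2 gives $W(v)\to0$ as $v\to-\infty$.

On the other hand, $h^0(ve_v)=e^{\sigma-t}ve_v$. The derivative of $h^0$ at this point is $L$ composed with the null rotation of parameter $v\beta$. For bounded $v$ its norm is $O(A^2)$. Pulling back by it is thus an operator of norm $O(A^4)$, polynomial in $v$ of bounded degree. Replace $W$ along the image path by its Taylor polynomial of degree $3$. After pulling back, the error is $O(A^4e^{4(\sigma-t)})=O(e^{8\sigma})$. Hence $W(v)$ is a limit of polynomials of bounded degree, so it is a polynomial. It must be zero, which contradicts $W_x\neq0$.
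\end{proof}

In particular, for $x\in\Omega$ the frames $b^0$ eventually lie in a compact set depending only on $M$. So $\Sigma$ has uniform size and uniformly bounded geometry. At points of $\Omega$ we now always use these frames, and write $h,\rho$ for $h^0,\rho^0$.

\begin{corollary}\label{rankone}
Let $x\in\Omega$. If $w$ is bounded, $\rho(w)>0$ and $h(w)\to0$, then
$$D_wh=\frac A\rho\big(e_u\otimes du+o(1)\big),\qquad\rho=(1+o(1))\big(1+\beta\cdot y+\tfrac14|\beta|^2|y|^2\big).$$
\end{corollary}

\begin{proof}
By Lemma \ref{bounds}, $L\alpha=o(A)$ and $|d\rho|\lesssim A$. Now use \eqref{derivative}. The $u$-coordinate of $h(w)$ is $Au/\rho$, so $(\gamma+\frac12|\beta|^2v)u=o(\rho)$.
\end{proof}

Where $W_x$ is nonzero and radiative, let $\ell_x$ denote its line. This line field is continuous and equivariant on its domain. The next lemma makes the continuity uniform up to the boundary of $\Omega$.

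\begin{lemma}\label{nocross}
For every $\vartheta>0$ there is $d>0$ with the following property. If one sequence $f_k$ collapses at two points $x,x'\in\Omega$ at distance at most $d$, then the angle between $\ell_x$ and $\ell_{x'}$ is at most $\vartheta$.
\end{lemma}

\begin{proof}
Suppose the angle exceeds $\vartheta$. The hypersurfaces $\Sigma$ and $\Sigma'$ are tangent to $\ell_x^\perp$ and $\ell_{x'}^\perp$ and have uniform geometry. So they meet transversally within a distance $d'$ of $x$, where $d'\to0$ as $d\to0$.

The $v$-lines of $\Sigma$ are there nearly parallel to $\ell_x$, hence transverse to $\Sigma'$. Thus the shadow of $\Sigma$ meets $\Sigma'$ in dimension at most $1$, and vice versa. Since $n-2\geq2$, some point $z$ of the intersection lies in neither shadow. It is a limit of points $z_k\in\Sigma_k\cap\Sigma'_k$. By Fact \ref{plane} and Corollary \ref{rankone}, the kernel of $\lim D_{z_k}f_k/\|D_{z_k}f_k\|$ is a hyperplane within $O(d')$ of both $\ell_x^\perp$ and $\ell_{x'}^\perp$. This is impossible for small $d$.
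\end{proof}

\section{No invariant volume: Proof of Theorem \ref{nomeasure}}

Let $\Gamma$ and $E$ be as in Theorem \ref{nomeasure}.

\begin{lemma}\label{makecollapse}
Given a sequence $f_j\in\Gamma$, there are $h_l\in\Gamma$ and indices $j_l$ such that $h_lf_{j_l}^{-1}$ collapses at almost every point of $E$. The index $j_l$ may be taken as large as we wish once $h_l$ is chosen.
\end{lemma}

\begin{proof}
The natural unitary representation $U$ of $\Gamma$ on $L^2(E)$ has no invariant vector. So $0$ lies in the closed convex hull of every orbit. Let $\psi\geq0$ be a weak limit of a subsequence of $U(f_j^{-1})1$. There is $h_l$ with $\ip{U(h_l)\psi}1<1/l$. For large $j_l$ in the subsequence, $g_l=h_lf_{j_l}^{-1}$ satisfies
$$\int_Ee^{n\sigma(g_l,x)/2}\,dx=\ip{U(g_l)1}1<1/l .$$
Pass to a subsequence converging almost everywhere.
\end{proof}

By Lemma \ref{weyl}, $W$ is therefore radiative almost everywhere on $E$, and we may assume it is so everywhere on $E$. For $x\in E$ and $f\in\Gamma$, choose frames of $B_0$ at $x$ and $fx$ with $e_v\in\ell$. In them,
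$$D_xf(e_v)=\pm e^{\sigma-\lambda}e_v,\qquad D_xf(e_u)=\pm e^{\sigma+\lambda}\,(1,\nu,-\tfrac12|\nu|^2).$$
This defines an additive cocycle $\lambda(f,x)$, and a vector $\nu(f,x)\in\R^{n-2}$ up to rotation.

\begin{proposition}\label{notube}
For almost every $x\in E$, there is no sequence $f_j\in\Gamma$ with $\lambda(f_j,x)\to+\infty$ and $\nu(f_j,x)$ bounded.
\end{proposition}

\begin{proof}
Cover $M$ by countably many boxes foliated by lightlike geodesics, so that leaves of two different directions pass through each point. Almost every $x\in E$ has two properties in each box containing it. First, $x$ is a density point of $E$ in its leaf. Second, the slice of $E$ by a leaf, viewed in $L^1$, is approximately continuous at the leaf of $x$.

Fix such an $x$, and a leaf $c$ through $x$ with unit tangent $\xi\notin\ell_x$. Suppose the sequence $f_j$ exists. Then $t\to\infty$ and $|Df_j\xi|\asymp A\gtrsim1$. After extraction, $f_jx$ converges, $\ell_{f_jx}\to\ell_\infty$, and $\R Df_j\xi$ converges to a lightlike line other than $\ell_\infty$.

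\emph{Step 1: long lightlike segments.} In the frames \eqref{normal},
$$h(s\xi)=sL\xi/(1+s\ip\alpha\xi).$$
We claim that $|\ip\alpha\xi|\lesssim A$. If $\sigma\to-\infty$, this follows from Lemma \ref{bounds}. Suppose $\sigma$ is bounded below and $|\ip\alpha\xi|/A\to\infty$. Go to a small fixed $s$ with $s\ip\alpha\xi>0$. The image of the segment shrinks to a point. At its endpoint the conformal factor is $e^\sigma/\rho\leq A/\rho\to0$, and $|Dh(\xi)|/\|Dh\|\lesssim e^t/\rho\to0$. By Lemma \ref{weyl}, $W$ is radiative along $c$ there. Letting $s\to0$ gives $\xi\in\ell_x$, a contradiction.

So for small $\eps>0$, the segment $|s|\leq\eps/A$ of $c$ is mapped, with distortion $1+O(\eps)$, onto a lightlike segment $c_j$ through $f_jx$ of length comparable to $\eps$. Uniformly along it,
$$|Df_j^{-1}(\dot c_j)|\lesssim e^{-t}\,\|Df_j^{-1}\| .$$
We may assume that $c_j$ converges to a segment $c_\infty$, which is transverse to $\ell_\infty^\perp$. By Lemma \ref{makecollapse}, there is a sequence $g_l\in\Gamma$, collapsing almost everywhere on $E$, such that
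\begin{equation}\label{bad}
|Dg_l(\dot c_{j_l})|/\|Dg_l\|\to0\quad\text{uniformly along }c_{j_l}.
\end{equation}

Each $f_jx$ is a limit of points of $E$ where $g_l$ collapses. Fix a small $\vartheta$. By Lemma \ref{nocross}, after shrinking $\eps$, the line $\ell_z$ is within $\vartheta$ of $\ell_\infty$ at all such points $z$ near $c_\infty$.

Now let $r>0$ be small. Take $j$ large, and apply $f_j$ to a suitable leaf close to $c$. By the choice of $x$, we obtain a lightlike segment $\tilde c$, $r$-close to $c_\infty$ in the $C^1$ topology, whose middle half contains a set $D\subset E$ of points where $g_l$ collapses, of length at least $C^{-1}$. Here and below, $C$ denotes constants independent of $r$ and of the point of $D$.

\emph{Step 2: $\beta$ is large.} Fix $z\in D$, and apply Section \ref{collapse} to $g_l$ at $z$. For large $l$, the hypersurface $\Sigma_l$ crosses $c_{j_l}$, uniformly transversally, at a parameter $w$ with $|w|\leq Cr$. Suppose $|\beta||w|\leq\frac12$ for infinitely many $l$. Then $\rho\geq\frac12$ on $[0,w]$, and the formula in Fact \ref{plane} shows that $h\to0$ there. Corollary \ref{rankone} then contradicts \eqref{bad}. Hence $|\beta|\geq1/(Cr)$ for large $l$.

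\emph{Step 3: a foliated strip.} Choose a spacelike vector $e\in\ell_\infty^\perp$ which is not orthogonal to $\dot c_\infty$. In a chart, consider
$$\Pi=\{\tilde c(\tau)+se:\ |s|\leq\eps_2\},$$
where $\eps_2\ll\eps$ is independent of $r$. This is a timelike surface. Let $\zeta$ be a unit timelike $1$-form on $M$, defined up to sign. The kernel of $g_l^*\zeta$ defines a smooth foliation of $\Pi$ by curves. Since $\ker\zeta$ is uniformly spacelike, a unit vector tangent to a leaf has image of norm at most $Ce^{\sigma(g_l,\cdot)}$.

Follow the leaf through $z\in D$, and let $w$ be the path whose lift projects to it. As long as $\rho\geq\frac12$, the image has length $o(1)$, so Corollary \ref{rankone} applies. The image speed is then $O(e^\sigma/\rho)=o(A/\rho)$, whence $du(\dot w)=o(1)$. So the leaf stays nearly parallel to $e$. Its coordinate $y$ has nearly constant direction, and $|y|$ is comparable to $|s|$.

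Choose the half of the leaf on which $y$ makes an angle at least $\pi/3$ with $-\beta$. There $1+\beta\cdot y+\frac14|\beta|^2|y|^2\geq\frac34$, so the inequality $\rho\geq\frac12$ persists. For large $l$, this half-leaf is therefore a graph over $s$. It reaches a side $|s|=\eps_2$ at a point $H(z)$ where, by Step 2,
$$\rho\geq1/(Cr^2).$$

\emph{Step 4: the holonomy expands too much.} The holonomy $H$ along the leaf multiplies the form $g_l^*\zeta$ by
$$\exp\int\frac{d\zeta(Dg_lX,Dg_lY)}{\zeta(Dg_lY)},$$
where $X$ is the unit tangent to the leaf and $Y$ is any transverse vector tangent to $\Pi$. Take $Y$ timelike. Then $|Dg_lY|\leq C|\zeta(Dg_lY)|$. The integral is at most $C$ times the length of the image of the leaf, so it tends to $0$. By Corollary \ref{rankone}, $|g_l^*\zeta(\partial_\tau)|$ is comparable to $A/\rho$ at both ends. Therefore $|H'(z)|\geq1/(Cr^2)$.

Let $D_l\subset\tilde c$ be the set of points with a half-leaf which is a graph over $s$, reaches a side, and satisfies this inequality. Distinct such half-leaves have distinct endpoints, and the sides have bounded length. So $D_l$ has length at most $Cr^2$. Each point of $D$ lies in $D_l$ for all large $l$. By Fatou's lemma, $C^{-1}\leq Cr^2$, which is false for small $r$.
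\end{proof}

\begin{corollary}\label{slow}
Let $S\subset\Gamma$ be compact and $\eps>0$. For almost every $x\in E$ there is $C(x)$ with the following property. Let $f_j=s_j\cdots s_1$ with $s_i\in S$, and suppose $\sigma(f_j,x)\leq\eps k$ for all $j\leq k$. Then
$$N(f_k,x)\leq C(x)\,e^{C_0\eps k},$$
where $C_0$ is a universal constant.
\end{corollary}

\begin{proof}
Write $\sigma_j,\lambda_j,\nu_j$ for the data of $(f_j,x)$. The chain rule gives $|\nu_m|\leq C\sum_{j\leq m}e^{\lambda_j-\lambda_m}$. Let $m\leq k$ maximize $\lambda_m-\eps m$. Then $|\nu_m|\leq C\sum_ie^{-\eps i}$. By Proposition \ref{notube}, $\lambda_m\leq C(x)$. Hence $\lambda_j\leq\eps k+C(x)$ for all $j\leq k$.

Let $i\in\{1,2\}$ be the least index with $W_i(x)\neq0$. Null rotations about $\ell$ do not change this component, so $2\sigma_j+i\lambda_j\geq-C(x)$. Together with the two upper bounds, this gives $|\sigma_j|,|\lambda_j|\leq2\eps k+C(x)$. We get bounds of the required form for $\nu_j$, then for $(D_xf_j)^{\pm1}$, and finally for $d\sigma(f_k,\cdot)=\sum_jf_{j-1}^*d\sigma(s_j,\cdot)$.
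\end{proof}

By \eqref{cheb} and the Borel--Cantelli lemma, for $S=\{f\}$ the hypothesis of Corollary \ref{slow} holds at almost every $x$, for all large $k$. This proves Theorem \ref{nomeasure}.

\section{Homogeneous ergodic components}\label{components}

In this section and the next two we assume the hypotheses of Theorem \ref{localglobal}. The map $\Phi(a,x)=(\mathrm{shift}(a),a_0x)$ preserves the finite measure ${\bf P}\times\vol_{\hat g}$ on $S^{\Z}\times V$. In this section, \emph{invariant} means invariant under $\Phi$. Statements about a fixed $a$ hold for almost every $a$, and we write $f_k$ for $f_k^a$. Geodesics and parallel transport refer to $\hat g$.

Let $Y$ be the set where the top exponent $\chi$ is positive. The cocycle $\sigma$ is a coboundary, so the exponents are $\chi,0,-\chi$. Oseledets' theorem gives an invariant splitting $T_xM=E^+\oplus E^0\oplus E^-$ over $Y$. By recurrence, $E^\pm$ are lightlike lines and $E^0$ is their orthogonal.

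Let $J=\diag(1,0,\dots,0,-1)\in\p$ and $I=\exp(\R J)$. Let $\mathcal Q\to Y$ be the bundle of $\hat g$-isometric frames with $e_u\in E^+$ and $e_v\in E^-$. Then $X=\mathcal Q/I$ is a compact extension of $Y$, with a finite invariant measure.

\begin{fact}\label{weightzero}
An invariant, measurable, $I$-equivariant map, from a subset of $\mathcal Q$ to a finite-dimensional representation in which $J$ is $\R$-diagonalizable, almost everywhere takes values of weight $0$. So it descends to $X$.
\end{fact}

\begin{proof}
Evaluate the map on frames with $|e_u|=1$. A component of nonzero weight would grow or decay exponentially along orbits, contrary to Poincar\'e recurrence.
\end{proof}

\subsection{Regularity of the splitting}

\begin{lemma}\label{lipschitz}
Up to a null set, $Y$ is the union of an invariant family of open sets $U_a\subset V$. On $U_a$ the fields $E^\pm$ are distinct and locally Lipschitz, with constants independent of $a$.
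\end{lemma}

\begin{proof}
Fix a small ball $O$ with compact closure in $V$. Call $x\in O$ \emph{regular} if its forward exponent exists and is positive, and if for each $\delta>0$ some compact $K\subset G\cdot O$ contains $f_kx$ outside a set of times of upper density at most $\delta$. At such a point the most contracted direction of $D_xf_k$ converges to a line $E_x^-$. Almost every point of $Y$ over $O$ is regular.

\emph{The field $E^-$ is Lipschitz on the regular set.} This is Zeghib's argument. Let $x,x'$ be regular, at distance $d$. There are $h,h'\in G$ such that $hf_kx$ and $h'f_kx'$ both lie in $O$ for infinitely many $k$. Let $\ell_k\to E_x^-$ be the most contracted direction of $hf_k$. On $\ell_k^\perp$, the derivative of the isometry $hf_k$ is uniformly bounded. So geodesics of a uniform length tangent to $\ell_k^\perp$ have their images in a fixed compact subset of $V$. Isometries commute with parallel transport. Hence, along these geodesics, the most contracted direction of $f_k$ is asymptotic to the transport of $\ell_k$. The same holds at $x'$.

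If the angle between $E_x^-$ and $E_{x'}^-$ exceeds $Cd$, the two hypersurfaces swept out by these geodesics cross. At a crossing point the transported lines agree in the limit. The holonomy of a geodesic triangle with one side of length $d$ is $O(d)$. So the angle is $O(d)$ in every case.

\emph{Saturation.} Extend $E^-$, and likewise $E^+$, to Lipschitz line fields on $O$. Let $x$ be a typical point of $Y$. When $f_kx$ returns to a compact subset of $V$, any given segment of the geodesic tangent to $E_x^-$ is contracted towards $f_kx$. So this geodesic is complete, and near $x$ it consists of regular points and is an integral curve of $E^-$. Forward Birkhoff averages of continuous, compactly supported functions are constant along it. The same holds for $E^+$ and backward averages. Lipschitz flows preserve null sets. Hopf's argument therefore shows that invariant subsets of $Y$ are saturated by both families of lines, up to null sets.

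Let $Y_\eps$ be the invariant set where the exponential map of $V$ is defined on the closed $\eps$-ball of $E^0$. The derivative of $f_k$ is isometric on $E^0$. Looking at return times to a compact set on which $E^0$ is continuous, we see that the exponent is constant on the resulting disc through a typical point. For typical $x\in Y_\eps$, the $E^+$-lines through the $E^-$-line of $x$ form a Lipschitz surface, almost all of whose points are typical points of $Y_\eps$. The discs through this surface give a bi-Lipschitz parametrization of a neighborhood of $x$. So $Y$ has full measure in that neighborhood.
\end{proof}

Write $\mathcal Q_a$ and $X_a$ for the bundles over $U_a$. Decompose the Levi-Civita connection as $\nabla=\nabla^0+\Theta$, where $\nabla^0$ preserves the splitting and $\Theta$ takes values in the part of $\mathfrak o(TM)$ of weights $\pm1$. Lift $E^\pm$ to $X_a$ using $\nabla^0$. The lifted lines are again contracted at return times. So Hopf's argument shows that invariant functions on $X$ are almost everywhere constant along them.

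\begin{lemma}\label{smooth}
The splitting is smooth on $U_a$, and $\Theta(E^0)=0$.
\end{lemma}

\begin{proof}
The tensor $\Theta$ is locally bounded and invariant. By Fact \ref{weightzero} it has weight $0$, so $\Theta(E^0)=0$. Its components are invariant functions on $X$, so $\nabla^0_\xi\Theta=0$ weakly for $\xi\in E^\pm$. For $\eta\in E^0$, the structure equation gives, weakly,
$$(\nabla^0_\eta\Theta)(\xi)=\big(\text{the part of }R(\eta,\xi)\text{ of weights }\pm1\big)+\big(\text{terms quadratic in }\Theta\big),$$
where $R$ is the curvature of $\hat g$. So $\Theta$ is locally Lipschitz. The pair formed by the splitting and $\Theta$ now satisfies a total differential system with smooth coefficients, and is smooth.
\end{proof}

\subsection{Smooth invariant functions}
We will twice use the following remark. Suppose that smooth vector fields $X_i$ span the tangent space, and that all the $X_i^jF$ are locally bounded. Then $F$ is smooth, because the operators $\sum_iX_i^{2j}$ are elliptic.

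Let $\z$ be the space of vector fields, on the isometric frame bundle of $\hat g$, spanned by $\mathfrak o(n-2)$ and by the standard horizontal fields in the $y$-directions. They commute with $G$ and $I$. By Lemma \ref{smooth}, they define fields on $X_a$ which, together with $E^\pm$, span $TX_a$.

Take a smooth, compactly supported function on the frame bundle modulo $I$, multiply it by a continuous function of $a$, and restrict it to $X$. Its Birkhoff sums have uniformly bounded $\z$-derivatives of each order after averaging, so the same is true of the limit $F$. Also $F$ is constant along $E^\pm$. Thus $F$ is smooth on $X_a$. We obtain countably many invariant functions $F_i$, smooth on each $X_a$, whose span is dense among the invariant $L^2$ functions.

Let $X'\subset X$ be the set where the rank of the family $(dF_i)$ attains its essential maximum. It is invariant and has positive measure. Each $X'_a$ is open, and is foliated by the components of the level sets of $(F_i)$. We embed $\mathcal Q_a$ in $B$ by the Levi-Civita connection of $\hat g$. Let $\cc$ be the centralizer of $J$ in $\g$.

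\begin{proposition}\label{component}
For almost every point of $X'$, the preimage $Q\subset B$ of its leaf has the following properties.
\begin{enumerate}
\item Any invariant measurable function on $X$, prescribed in advance, is almost everywhere constant on $Q$.
\item $\omega(TQ)$ is a constant subspace $\q=\R N^-\oplus\q_0\oplus\R N^+$, with $J\in\q_0\subset\cc$ and $[J,N^\pm]=\pm N^\pm$. The curvature $\kappa$ is constant on $Q$.
\item Let $O\subset X$ be an invariant set with open fibers, prescribed in advance. The flows of a basis of $\q$ keep almost every point of $Q\cap O$ in $Q\cap O$ for all time.
\item The constant fields on $Q$ form a unimodular Lie algebra, and $Q/I$ has finite volume for the measure they define.
\end{enumerate}
\end{proposition}

\begin{proof}
An invariant function is almost everywhere a function of the $F_i$, so Fubini's theorem gives (1). In particular, invariant functions which are smooth on the $X'_a$ are constant on leaves. This applies to the $\z$-derivatives of the $F_i$. By Fact \ref{weightzero}, it also applies to $\kappa$, and to the values of $\omega$ on $\z$ and on the $\nabla^0$-horizontal lifts of $e_u$ and $e_v$. This proves (2).

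For (3) we may assume $O\subset X'$. Consider a typical point of $O$. Infinitely often, its forward orbit lies in a fixed compact set of frames modulo $I$, at the center of a ball of fixed radius in $O$. Any given segment of its $E^-$-line is eventually contracted into such a ball, so it lies in $O$. The same holds for $E^+$. Next, project a fixed element of $\z$ orthogonally onto the subspace of $\z$ tangent to the leaves. This gives an invariant vector field. Its exit time from $O$ is an invariant function, hence almost everywhere constant on $Q$. Since it decreases along the flow, it is infinite.

The Jacobians of finite subfamilies of $(F_i)$, computed in $\z$, are constant on leaves. The coarea formula thus shows that almost every leaf has finite volume. The fields of $\q_0$ descend to $Q/I$ and have constant divergence there. By (3) and finiteness of the volume, the divergence is zero. The fields $N^\pm$ shift weights, so their adjoint operators have trace zero. This gives (4).
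\end{proof}

Countably many functions and sets may be prescribed at once. By Fubini's theorem, (1) also holds for almost every member of a prescribed measurable family of functions.

\section{From one component to the whole manifold}\label{spread}

\subsection{Transport}
Let $P^J$ be the centralizer of $J$ in $P$. A \emph{transport} is a finite composition $\Psi$ of maps $\exp(\cdot,\eta)$, with $\eta\in\cc$, and of right translations by $P^J$. It is a diffeomorphism between open subsets of $B$, and it commutes with $G$ and $I$. Call it \emph{rational} if its parameters lie in fixed countable dense subsets.

Apply Proposition \ref{component} to the domains of the rational transports and, by Fact \ref{weightzero}, to the functions $\kappa\circ\Psi$. Fix a resulting $Q$. The domain of a rational transport then meets $Q$ in an empty or a conull set, on which $\kappa\circ\Psi$ is constant. By continuity, $\kappa\circ\Psi$ is constant on $Q$, where defined, for every transport.

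Read through $\omega$, the derivative of $(b,\eta)\mapsto\exp(b,\eta)$ solves a linear differential equation whose coefficients depend only on $\eta$ and on $\kappa$ along the path. So $D\Psi$ is constant on $Q$ as well. Let $d=\dim Q$, fix a generator of $\bigwedge^d\q$, and let $\Lambda_\Psi\in\bigwedge^d\g$ be its image under $D\Psi$. Define
$$\mathcal C=\overline{\{(\Psi(q),\Lambda_\Psi)\}}\ \subset\ B\times\big(\textstyle\bigwedge^d\g\setminus\{0\}\big),$$
where $q$ ranges over $Q$ and $\Psi$ over the transports defined at $q$. The pairs with $\Psi$ rational and $q$ typical are dense in $\mathcal C$; we call them \emph{typical}. For $(b,\Lambda)\in\mathcal C$, let $[\Lambda]\subset\g$ be the corresponding $d$-dimensional subspace. It contains $J$, is invariant under $\mathrm{ad}\,J$, and has one line of each weight $\pm1$.

\begin{fact}\label{leaves}
Let $(b,\Lambda)\in\mathcal C$.
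\begin{enumerate}
\item The points $b'$ reached from $b$ with $\omega$-velocity in $[\Lambda]$ form an integral manifold $Q(b,\Lambda)$ of $\omega^{-1}[\Lambda]$. It is locally a unimodular Lie group, and $(b',\Lambda)\in\mathcal C$.
\item If a transport $\Psi$ is defined at $b$, then $\kappa\circ\Psi$ is constant near $b$ on $Q(b,\Lambda)$, and $(\Psi(b),D\Psi(\Lambda))\in\mathcal C$.
\item For a typical pair $(\Psi(q),\Lambda_\Psi)$, almost every point of this integral manifold lies in $\Psi(Q)$.
\end{enumerate}
\end{fact}

\begin{proof}
First take a typical pair. By Proposition \ref{component} (3) and Fubini's theorem, for almost all choices of times, a concatenation of the basis flows starting at $q$ stays in $Q$ and in the domain of $\Psi$. The images of these concatenations approximate every path from $b$ with velocity in $[\Lambda]$. So $(b',\Lambda)\in\mathcal C$ and $\kappa_{b'}=\kappa_b$. The brackets of the constant fields of $[\Lambda]$ are therefore constant on the reachable set, and lie in $[\Lambda]$. This gives (1). The concatenations parametrize the integral manifold submersively, which gives (3). Statement (2) was shown above. Both (1) and (2) pass to limits.
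\end{proof}

\subsection{The volume inequality}

\begin{lemma}\label{volume}
For every compact $K\subset B$ there is $C$ such that, whenever $(b,\Lambda)\in\mathcal C$, $p\in P$ and $bp\in K$,
$$|\Ad(p^{-1})J|\leq C\,|\Ad(p^{-1})\Lambda| .$$
\end{lemma}

\begin{proof}
We may assume that the pair is typical. Put $J_1=\Ad(p^{-1})J$ and $\Lambda_1=\Ad(p^{-1})\Lambda$. Let $\Delta$ be the image under $\exp(bp,\cdot)$ of a ball of $[\Lambda_1]$, of small radius depending only on $K$. This is an embedded piece of $Q(b,\Lambda)p$. For the measure dual to $\Lambda_1$, its volume is at least $c/|\Lambda_1|$.

If two points of $\Delta$ differ by $\exp(sJ_1)$, then this element lies in a fixed compact subset of $P$. In $\R^{2,n}$ we have $\exp(sJ_1)-\exp(-sJ_1)=2\sinh(s)J_1$, so $|s|\leq C/|J_1|$.

By Fact \ref{leaves} (3), $\Psi^{-1}(\Delta p^{-1})$ contains a subset of $Q$ of volume at least $c/|\Lambda_1|$. It meets each $I$-orbit in length at most $C/|J_1|$. Hence $|J_1|/|\Lambda_1|\leq C'\vol(Q/I)$.
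\end{proof}

\begin{corollary}\label{nofocus}
For $(b,\Lambda)\in\mathcal C$, the lines of weight $\pm1$ in $[\Lambda]$ do not lie in $\p$.
\end{corollary}

\begin{proof}
Suppose $N\in[\Lambda]\cap\p$ is nonzero of weight $\pm1$, and let $p_s=\exp(sN)$. By Fact \ref{leaves} (1), $(bp_s,\Lambda)\in\mathcal C$. Since $\kappa(N,\cdot)=0$, the nilpotent operator $\mathrm{ad}\,N$ preserves $[\Lambda]$. So $\Ad(p_s)\Lambda=\Lambda$. Lemma \ref{volume}, with $p=p_s^{-1}$, says that $\Ad(p_s)J=J\mp sN$ is bounded, which is absurd.
\end{proof}

\subsection{Global Killing fields}
An element of $\p$ conjugate to $J$ will be called a \emph{boost}. So will a conformal vector field at a zero where its lift is given by such an element.

\begin{proposition}\label{global}
The universal cover $\widetilde M$ carries a $d$-dimensional Lie algebra $\ff$ of conformal vector fields, and a smooth family of fields $J_x\in\ff$ such that $J_x$ is a boost at $x$. Over each $x$ there is $(b,\Lambda)\in\mathcal C$ with $\omega_b(J_x)=J$ and $\omega_b(\ff)=[\Lambda]$.
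\end{proposition}

\begin{proof}
Let $(b,\Lambda)\in\mathcal C$. Near $(b,0,1)$, consider
\begin{equation}\label{tube}
Q(b,\Lambda)\times\cc\times P\to B,\qquad(b',\eta,p)\mapsto\exp(b',\eta)\,p .
\end{equation}
By Corollary \ref{nofocus}, $[\Lambda]+\cc+\p=\g$, so this is a submersion. By Fact \ref{leaves} (2), the pullback of $\omega$, read in the constant fields, does not depend on $b'$. The local vector fields on $Q(b,\Lambda)$ commuting with the constant fields therefore preserve this pullback. They descend to a $d$-dimensional algebra $\ff$ of conformal fields near $\pi(b)$.

The pullback is in particular $I$-invariant, so it respects weights. Thus, for $p\in P^J$, the map \eqref{tube} has constant rank $\dim\cc+2$. Its image is locally a $P^J$-reduction of $B$, on which the constant field $J$ is tangent to the $\ff$-orbits. This defines $J_x$.

Let $\mathcal D\subset\mathcal A\oplus\bigwedge^d\mathcal A$ be the set of elements represented by $(J,\Lambda)$ in a frame $b$ with $(b,\Lambda)\in\mathcal C$. By unimodularity and Fact \ref{leaves}, $J_x$ and the wedge of a suitable fixed basis of $\ff$ form a local section of $\mathcal D$. Starting from a nearby value of this section gives the same $\ff$ and the same reduction. These sections therefore make $\mathcal D$ a Hausdorff space, \'etale over $M$.

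It remains to show that paths lift, for then each component of $\mathcal D$ covers $M$. Suppose that a path $c:[0,1]\to M$ has been lifted over $[0,1)$. Conformal fields are parallel sections of $\mathcal A$, so the second component of the lift has a nonzero limit. By Lemma \ref{volume}, the first component is bounded. The set of boosts is closed in $\p$. So along some $s_i\to1$, the lift is represented by pairs converging in $\mathcal C$. The submersions \eqref{tube} at these pairs converge to a submersion. The corresponding sections are therefore defined on balls of a fixed radius, and the lift extends to $s=1$.
\end{proof}

We again write $E^\pm$ for the smooth lightlike line fields on $\widetilde M$ given by the eigenlines of $J_x$.

\section{The invariant metric: Proof of Theorem \ref{localglobal}}

The structure just built depends on $a$, and need not be preserved by $G$. We first bound the conformal factors of $G$, and then smooth the resulting invariant metric.

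\begin{fact}\label{bounded}
The function $\sigma$ is bounded on $G\times M$.
\end{fact}

\begin{proof}
It suffices to show that the set $Z$ of Section \ref{collapse} is empty. Let $O=M\setminus Z$. It contains $V$, because $\phi$ is bounded. When choosing $Q$, we also prescribe the sets $\Psi^{-1}\pi^{-1}(O)$, for $\Psi$ rational, in Proposition \ref{component} (3). Work in $\widetilde M$. Approximating by typical pairs, we find that every short segment of an $E^\pm$-line starting in $O$ is a $C^1$-limit of curves contained in $O$.

This has two consequences. First, the interior $O'$ of $\overline O$ is saturated by the $E^\pm$-lines. Second, $Z\cap O'$ contains no piece of hypersurface transverse to $E^+$ or to $E^-$, since some of those curves would cross it.

Suppose $Z\neq\emptyset$. A lightlike hyperplane is transverse to $E^+$ or $E^-$. So Lemma \ref{Zbig} shows that $O'\neq\widetilde M$. Take a small coordinate ball in $O'$ whose boundary touches the complement of $O'$ at a point $x$. Then $x\in Z$. The tangent hyperplane of the ball at $x$ contains $E^+$ and $E^-$, so it is timelike. The half-cone or hypersurface of Lemma \ref{Zbig} therefore enters the ball arbitrarily close to $x$. There it is transverse to $E^+$ or $E^-$, a contradiction.
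\end{proof}

Let $\varphi_0=\sup_{f\in G}\sigma(f,\cdot)$. The bounded measurable metric $e^{2\varphi_0}g$ is $G$-invariant. On the $L^2$ space of its volume, $G$ acts by the affine isometries $\psi\mapsto\psi\circ f+\sigma(f,\cdot)$, which fix $\varphi_0$. Let $\varphi$ be the point nearest to $\varphi_0$ in the closed convex hull of $\{\sigma(f,\cdot):f\in G\}$. Then $\varphi$ is bounded and $e^{2\varphi}g$ is $G$-invariant. We will show that $\varphi$ is smooth.

\begin{fact}
The component $Q$ can be chosen so that $\ff$ preserves $e^{2\varphi}g$.
\end{fact}

\begin{proof}
Let $\psi(b)$ be the scale of the frame $b$ relative to this metric. It is invariant under $G$ and $I$. Prescribe in Proposition \ref{component} (1) the functions $q\mapsto\psi(\exp(\Psi(q),\eta))$, for $\Psi$ rational and almost every $\eta\in\cc$. For a typical pair, the pullback of $\psi$ by \eqref{tube} is then independent of $b'$ almost everywhere. So the local algebra $\ff$ of that pair preserves the metric. This is an equation of distributions, and it passes to limits in $\mathcal C$.
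\end{proof}

Let $\kk\supset\ff$ be the Lie algebra of all conformal fields on $\widetilde M$ preserving $e^{2\varphi}g$. It is normalized by all lifts of elements of $G$. Let $\kk(x)$ be the stabilizer of $x$, viewed in $\p$ by means of a frame. Identify $\g$ with $\bigwedge^2\R^{2,n}$, so that the nilradical of $\p$ is $\p_+=o\wedge o^\perp$.

We have $\kk(x)\cap\p_+=0$. Indeed, a nonzero field in this intersection has a flow with holonomy \eqref{mobius}, with $L=\mathrm{Id}$ and $\alpha=s\alpha_0$. By Lemma \ref{follow}, it contracts a short lightlike segment $[0,w]$ with $\ip{\alpha_0}w>0$, with conformal factor $1/(1+s\ip{\alpha_0}w)\to0$. This contradicts the boundedness of $\varphi$.

In the fiber at $x$ of $B\times_P\R^{2,n}$, let $\mathcal N_x$ be the common kernel of the boosts in $\kk(x)$.

\begin{fact}\label{bundle}
The spaces $\mathcal N_x$ form a smooth $G$-invariant subbundle, of Lorentz signature, containing $o$. In a frame $b$ over $x$, let $\cc'=\mathfrak o(\mathcal N_x)$. Then $\omega_b(\kk)+\cc'+\p=\g$, and $\mathcal N$ is given by one fixed subspace in all the frames $\exp(b,\eta)$ with $\eta\in\cc'$.
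\end{fact}

\begin{proof}
Take a frame in which $J_x=J=e_+\wedge e_-$, with $e_\pm$ isotropic. The parts of $\kk(x)$ of weight $\pm1$ have the form $e_\pm\wedge U_\pm$, where $U_\pm$ is orthogonal to $e_+$, $e_-$ and $o$. Since $\kk(x)\cap\p_+=0$, we have $o\notin U_\pm$. If $o=u_++u_-$ with $u_\pm\in U_\pm$, then $[e_+\wedge u_+,e_-\wedge u_-]$ equals $\pm u_+\wedge o\in\p_+\setminus\{0\}$ modulo $\R J$, which is again impossible. So $U=U_++U_-$ is spacelike.

The space $T=\R e_+\oplus U\oplus\R e_-$ is $\kk(x)$-invariant. Its orthogonal has Lorentz signature and contains $o$. A boost is $\R$-diagonalizable and kills $o$, so every boost in $\kk(x)$ kills $T^\perp$. The elements $J+e_\pm\wedge u$, with $u\in U_\pm$, are boosts. Hence $\mathcal N_x=T^\perp$. The tangent space to the $\kk$-orbit contains $E^\pm$, by Corollary \ref{nofocus}, and it is $\kk(x)$-invariant. So it contains the image of $T$ in $o^\perp/\R o$. This gives $\omega_b(\kk)+\cc'+\p=\g$.

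The function $\dim U_++\dim U_-$ is upper semicontinuous on $\widetilde M$. Suppose it is maximal at $x$. An element $\eta\in\cc'$ commutes with $J$ and with $e_\pm\wedge U_\pm$. So the corresponding fields have the same $\omega$-values at $\exp(b,\eta)$ as at $b$, and $J$ still represents the boost of Proposition \ref{global} there. By maximality, $U_\pm$ and $\mathcal N$ are the same in these frames. Applying to these points the flows of $\kk$, we fill a neighborhood of $x$, on which $\mathcal N$ is therefore smooth.

The number $\dim U_++\dim U_-$ does not depend on the choice of boost in $\kk(x)$. Indeed, all such boosts lie in the subalgebra of $\mathfrak o(T)$ generated by $J$ and $e_\pm\wedge U_\pm$. This subalgebra is algebraic of real rank one, so they are conjugate in it up to sign. The set where the maximum is attained is thus open as well as closed, and is all of $\widetilde M$.
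\end{proof}

\subsection*{End of the proof}
Consider the frames in which $\mathcal N$ is a fixed subspace $\mathcal N_0$, and let $B'$ be their quotient by $O(\mathcal N_0^\perp)$. This is a principal bundle over $M$ with group $P'=P\cap O(\mathcal N_0)$, the stabilizer of a point in a \emph{Riemannian} M\"obius group. By Fact \ref{bundle}, $B'$ carries the constant fields of $\cc'$, and $G$ acts on it preserving them. Lemma \ref{follow} holds in $B'$, with the same proof.

We claim that $G$ maps each compact subset of $B'$ into a compact set. Write the holonomy in $P'$ in the form \eqref{mobius}. The part $L$ is a Euclidean similarity, bounded together with its inverse by Fact \ref{bounded}. Suppose $|\alpha|\to\infty$. Along the segment $s\alpha/|\alpha|$, $s\geq0$, we have $\rho=(1+s|\alpha|/2)^2$ and $h\to0$. The sequence collapses there, contrary to Fact \ref{bounded}.

Let $\psi$ be the smooth function on $B'$ giving the logarithm of the $g$-scale of a frame. Then $\sigma(f,\cdot)=\psi\circ f-\psi$. By the claim, its derivatives of each order along $\cc'$ are bounded on compact sets, uniformly in $f$. These bounds pass to the closed convex hull, hence to $\varphi$. Along a field $X\in\kk$, the derivative $X\varphi=-\frac1n\operatorname{div}_gX$ is smooth. The fields of $\cc'$ and $\kk$ span $TB'$ locally, so $\varphi$ is smooth. This proves Theorem \ref{localglobal}. \qed

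\section{Essential manifolds: Proof of Theorem \ref{main}}

Suppose that $M$ is essential, and let $G=\Conf(M)$.

\begin{lemma}\label{finite}
Let ${\bf P}$ be a stationary sequence with values in a compact set $S\subset G$. Let $\mu$ be a finite, absolutely continuous, $S$-invariant measure on $\Omega$. Then $\frac1k\log N(f_k^a,x)\to0$ for ${\bf P}\times\mu$-almost every $(a,x)$.
\end{lemma}

\begin{proof}
Since $d\sigma(f_k^a,\cdot)=\sum_{j<k}(f^a_j)^*d\sigma(a_j,\cdot)$, it suffices to show that the exponents of the derivative vanish. The bounded cocycle $\sigma$ is a measurable coboundary, so the exponents are $\chi,0,-\chi$. Suppose $\chi>0$ on a set of positive measure. As in Fact \ref{weightzero}, recurrence shows that $W_x=W_0$ there, in a frame adapted to the Oseledets splitting.

Such a tensor is a critical point of the norm on its $O(n,{\bf C})$-orbit. Indeed, $J$ kills it, the other boost generators map it to weights $\pm1$, and the imaginary rotations contribute nothing because it is real. By the Kempf--Ness theorem \cite{KN}, the orbit of a critical vector is closed. So some real, homogeneous, $O(1,n-1)$-invariant polynomial $\mathcal P$, of degree $m>0$, does not vanish on $W_x$. The invariants are finitely generated, so one $\mathcal P$ serves on a set of positive measure.

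On $V=\{\mathcal P(W)\neq0\}$, the metric $|\mathcal P(W)|^{1/m}g$ is smooth, bounded and $G$-invariant. By Theorem \ref{localglobal}, $M$ is not essential, a contradiction.
\end{proof}

\emph{Proof of (1).} Let $E\subset\Omega$ be the $f$-invariant set where the exponents of $f$ do not vanish. By Lemma \ref{finite}, with $S=\{f\}$, it carries no nonzero, finite, absolutely continuous invariant measure. By Theorem \ref{nomeasure}, it is a null set. \qed

\medskip
\emph{Proof of (2).} Suppose $\Omega\neq\emptyset$. Fix a compact $S\subset G$ and $\eps>0$. We will find a probability measure $\mu$ on $M$ such that, for large $k$,
\begin{equation}\label{half}
\mu\{x:N(f,x)\leq e^{\eps k}\}\geq\tfrac12\qquad\text{for all }f\in S^k .
\end{equation}
By Fubini's theorem and Lemma \ref{packing}, the Haar measure of $S^k$ is then at most $2e^{C\eps k}$. So $G$ has subexponential growth.

Suppose first that $G$ preserves no nonzero, finite, absolutely continuous measure on $\Omega$. Apply Corollary \ref{slow} to $E=\Omega$, with $\eps'=\eps/(2C_0)$. Let $\mu$ be the normalized volume on a set of positive measure where $C(x)$ is bounded. By \eqref{cheb}, for each word of length $k$, the hypothesis of the corollary fails only on a set of volume at most $ke^{-n\eps'k}\vol(M)$. This gives \eqref{half}.

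Otherwise, let $\mu$ be an absolutely continuous $G$-invariant probability measure on $\Omega$. The functions
$$\psi_k(a)=\int\log N(f_k^a,x)\,d\mu(x)\geq0$$
form a continuous subadditive sequence over the shift on the compact space $S^{\Z}$. For such a sequence, $\lim\frac1k\max\psi_k$ is the supremum of $\lim\frac1k\int\psi_k\,d{\bf P}$ over the ergodic invariant measures ${\bf P}$ (see \cite{Sc}). By Lemma \ref{finite}, this supremum is $0$. Markov's inequality now gives \eqref{half}. \qed

\begin{thebibliography}{DFMPZ}

\bibitem[CS]{CS} A. \v Cap and J. Slov\'ak, \emph{Parabolic geometries I}, Math. Surveys Monogr. 154, Amer. Math. Soc., 2009.

\bibitem[DG]{DG} G. D'Ambra and M. Gromov, \emph{Lectures on transformation groups: geometry and dynamics}, Surveys in Differential Geometry 1 (1991), 19--111.

\bibitem[DMZ]{DMZ} M. Deffaf, K. Melnick and A. Zeghib, \emph{Actions of noncompact semisimple groups on Lorentz manifolds}, Geom. Funct. Anal. 18 (2008); arXiv:math/0601165.

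\bibitem[DFMPZ]{DFMPZ} S. Dumitrescu, C. Frances, K. Melnick, V. Pecastaing and A. Zeghib, \emph{A local Lorentzian Ferrand--Obata theorem for conformal vector fields}, arXiv:2511.03713.

\bibitem[Fe]{Fe} J. Lelong-Ferrand, \emph{Transformations conformes et quasi-conformes des vari\'et\'es riemanniennes compactes}, Acad. Roy. Belg. Cl. Sci. M\'em. 39 (1971).

\bibitem[Fr1]{Fr1} C. Frances, \emph{Sur les vari\'et\'es lorentziennes dont le groupe conforme est essentiel}, Math. Ann. 332 (2005), 103--119.

\bibitem[Fr2]{Fr2} C. Frances, \emph{D\'eg\'enerescence locale des transformations conformes pseudo-riemanniennes}, Ann. Inst. Fourier 62 (2012); arXiv:1008.2436.

\bibitem[Fr3]{Fr3} C. Frances, \emph{About pseudo-Riemannian Lichnerowicz conjecture}, Transform. Groups 20 (2015); arXiv:1211.0635.

\bibitem[Fr4]{Fr4} C. Frances, \emph{Isometry group of Lorentz manifolds: a coarse perspective}, Geom. Funct. Anal. 31 (2021); arXiv:2102.09213.

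\bibitem[FM1]{FM1} C. Frances and K. Melnick, \emph{Formes normales pour les champs conformes pseudo-riemanniens}, Bull. Soc. Math. France 141 (2013); arXiv:1008.3781.

\bibitem[FM2]{FM2} C. Frances and K. Melnick, \emph{The Lorentzian Lichnerowicz conjecture for real-analytic, three-dimensional manifolds}, J. Reine Angew. Math. 803 (2023); arXiv:2108.07215.

\bibitem[KN]{KN} G. Kempf and L. Ness, \emph{The length of vectors in representation spaces}, Lecture Notes in Math. 732, Springer, 1979, 233--243.

\bibitem[Ko]{Ko} S. Kobayashi, \emph{Transformation groups in differential geometry}, Springer, 1972.

\bibitem[Kow]{Kow} N. Kowalsky, \emph{Noncompact simple automorphism groups of Lorentz manifolds and other geometric manifolds}, Ann. of Math. 144 (1996), 611--640.

\bibitem[LMZ]{LMZ} T. Leistner, L. Mehidi and A. Zeghib, \emph{Locally conformally homogeneous Lorentzian spaces}, arXiv:2602.02723.

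\bibitem[Me]{Me} L. Mehidi, \emph{Conformal quotients of plane waves, and Lichnerowicz conjecture in a locally homogeneous setting}, arXiv:2503.08614.

\bibitem[MP]{MP} K. Melnick and V. Pecastaing, \emph{The conformal group of a compact simply connected Lorentzian manifold}, J. Amer. Math. Soc. 35 (2022); arXiv:1911.06251.

\bibitem[Ob]{Ob} M. Obata, \emph{The conjectures on conformal transformations of Riemannian manifolds}, J. Differential Geom. 6 (1971), 247--258.

\bibitem[Pe1]{Pe1} V. Pecastaing, \emph{Lorentzian manifolds with a conformal action of $SL(2,\R)$}, Comment. Math. Helv. 93 (2018); arXiv:1609.00358.

\bibitem[Pe2]{Pe2} V. Pecastaing, \emph{Conformal actions of solvable Lie groups on closed Lorentzian manifolds}, arXiv:2307.05436.

\bibitem[Pe3]{Pe3} V. Pecastaing, \emph{Conformal actions of higher rank lattices on compact pseudo-Riemannian manifolds}, Geom. Funct. Anal. 30 (2020); arXiv:1901.01938.

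\bibitem[Sc]{Sc} S. J. Schreiber, \emph{On growth rates of subadditive functions for semiflows}, J. Differential Equations 148 (1998), 334--350.

\bibitem[Ze]{Ze} A. Zeghib, \emph{Isometry groups and geodesic foliations of Lorentz manifolds, Part I}, Geom. Funct. Anal. 9 (1999), 775--822.

\end{thebibliography}

\end{document}
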